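\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{empt}[prop]{}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{The smallest $p$-rank in a family of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be an algebraic closure of $\F_p$. We determine how large a subvariety
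of the Satake compactification of $\A_g$ over $k$ can be when its $p$-rank is
bounded below and the bound is not imposed by endomorphisms. In particular, a
subvariety of $\A_g$ of codimension at most $2g-3$ contains a point of
$p$-rank zero, unless its generic fiber contains a constant ordinary elliptic
curve. The number $2g-3$ is optimal.
\end{abstract}

\tableofcontents

\section*{Introduction}

A theorem of Raynaud says that a complete family of ordinary abelian varieties
is isotrivial (see \cite[Ch.~XI]{MB85}). Thus the $p$-rank cannot stay equal to
$g$ on a complete curve in $\A_g$. By the work of Oort, Koblitz and
Norman--Oort (\cite{Oor74}, \cite{Kob75}, \cite{NO80}), the locus of $p$-rank at
most $g-j$ has codimension $j$. This leads to the following problem: how many
parameters must a family have to be forced to meet this locus?

Raynaud's argument can be repeated on the locus of $p$-rank $g-1$, so two
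parameters are enough for $j=2$. The induction stops there. The locus of
$p$-rank $g-2$ contains the complete rational curves of Moret-Bailly
\cite{MB81}, and the Hodge bundle is not nef on them (see \cite{Che26} for recent
results on its positivity).

A general bound follows from the Ekedahl--Oort stratification. Oort proved in
\cite{Oor01} that its strata are quasi-affine. Boxer \cite{Box15} and
Goldring--Koskivirta \cite{GK19} proved that they become affine in the Satake
compactification $\A_g^*$. Consequently, if the $p$-rank is at least $g-h$ at
every point of a closed subvariety $Z$ of $\A_g^*$, then
\begin{equation}
\label{old}\tag{$\star$}
\dim Z\leq\binom{h+1}{2}.
\end{equation}
Equality holds for the product of $\A_h^*$ with a fixed ordinary abelian
variety. In this example, however, the $p$-rank is held up by a constant factor.
We know of no earlier improvement of \eqref{old}, even when the generic fiber has
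no endomorphisms other than $\Z$. In this paper we find the optimal bound for the
families whose $p$-rank is not held up by endomorphisms.
\bigskip

We now state the results. Let $Z$ be an irreducible closed subvariety of
$\A_g^*$ which meets $\A_g$, and let $A_Z$ be its geometric generic fiber. Up to
isogeny, $A_Z[p^\infty]$ is a product of groups $A_Z[\mathfrak{p}^\infty]$
indexed by the primes $\mathfrak{p}\mid p$ of the center of $\End^0(A_Z)$. Let
$r(A_Z)$ be the total height of the factors which are of multiplicative type.
Every abelian variety in the family has $p$-rank at least $r(A_Z)$. This number
is zero if $A_Z$ has no factor of type IV in Albert's classification. The
following statement gathers Theorem \ref{main}, Corollary \ref{drop},
Proposition \ref{sharp} and Theorem \ref{rankzero}.

\begin{Mthm}
Let $g\geq2$, and let $Z$ be as above.

(i) Let $f$ be the smallest $p$-rank of a point of $Z$. If
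$\dim Z\geq\binom{g-f}{2}+2$, then $f=r(A_Z)$.

(ii) Let $1\leq h\leq g-1$. If $A_Z$ has no factor of type IV and
$\dim Z\geq\binom{h}{2}+2$, then $Z$ has a point of $p$-rank less than $g-h$.
For every $p$, $g$ and $h$, this is false in dimension $\binom{h}{2}+1$.

(iii) Suppose that $Z$ has codimension at most $2g-3$. Then $Z$ has no point of
$p$-rank zero if and only if $A_Z$ contains an ordinary elliptic curve defined
over $k$. This is false in codimension $2g-2$.
\end{Mthm}

For instance, if $g\geq3$, every threefold without factor of type IV meets the
locus of $p$-rank at most $g-3$, as the count of dimensions suggests. Concerning
(iii), the bound \eqref{old} produces points of $p$-rank zero only in codimension
at most $g-1$.

We also deduce that a \emph{complete} subvariety of $\A_g$ without points of
$p$-rank zero has dimension at most $\binom{g-1}{2}+1$. This is optimal for
$g\leq3$. For $g\geq4$ we only determine the maximum up to an error of one. We
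also leave open whether the bound in (ii) can be made linear in $h$ for
generically ordinary families with large monodromy.

The idea of the proof is to descend the stratification only until the $p$-rank
becomes constant. Under the hypothesis of (i), the locus $Y$ obtained in this way
remains connected in every finite irreducible cover of $Z$. On each curve of $Y$,
semi-simplicity shows that the multiplicative part of the $p$-divisible group is
cut out by a $p$-adic combination of endomorphisms. These projectors are
canonical, so they agree where two curves meet. Their rational coordinates then
commute with the whole $\ell$-adic monodromy group, and therefore extend to $Z$.

Two steps have well-known antecedents. The use of affine stratifications to bound
cohomological dimension is classical (see \cite{RV04}). The splitting of the slope
filtration over a complete curve appears in Tsuzuki's work \cite{Tsu21}. Factors
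of the $p$-divisible group which are \'etale or multiplicative over a function
field are studied in \cite{Ros20}, \cite{Hel22} and \cite{Amb23}. In particular,
Helm's example \cite{Hel22} shows that they need not come from constant abelian
varieties.
\bigskip

The paper is organized as follows. In \S1, we recall the geometry of $\A_g^*$ and
define the invariant $r$. In \S2, we study complete families of constant
$p$-rank, allowing semi-abelian fibers. The aim of \S3 is a Lefschetz theorem
which extends the multiplicative projector from $Y$ to the whole family. In \S4,
we apply it to the Ekedahl--Oort strata, show that the resulting bound is optimal,
and give the applications to $p$-rank zero.

\subsection*{Notation and convention}
The prime $p$ is arbitrary, and $k=\overline{\F}_p$. Varieties are irreducible and
defined over $k$ unless otherwise stated. We fix an integer $N\geq3$ prime to $p$
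and a prime $\ell\nmid pN$. We denote by $\A_g$ the moduli space over $k$ of
principally polarized abelian varieties of dimension $g$ with symplectic level $N$
structure, and by $\A_g^*$ its Satake compactification. For level $N\ell^m$ we
write $\A_{g,m}$ and $\A_{g,m}^*$.

We put $\End^0=\End\otimes\Q$. Rational Dieudonn\'e modules and isocrystals are
contravariant and denoted by $\DD$, so $\mu_{p^\infty}$ has slope $1$. The
$p$-rank $\sigma(G)$ of a semi-abelian variety $G$ over an algebraically closed
field is the $\F_p$-dimension of $\Hom(\mu_p,G)$. It is the sum of the dimension of
the torus of $G$ and the $p$-rank of its abelian quotient.

\section{Preliminaries on Siegel varieties}

\subsection{The Satake compactification}
In this subsection, we list the properties of $\A_g^*$ that we shall use.

\begin{empt}
\label{satake}
We refer to \cite[V.2]{FC90} and \cite[7.2.4]{Lan13} for the following facts. The
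variety $\A_g^*$ is normal and projective. It is stratified by copies of
$\A_{g-t}$ for $0\leq t\leq g$. Thus a geometric point $x$ has a \emph{toric rank}
$t(x)$ and an \emph{abelian part} $B_x$. Its $p$-rank is
$\sigma(x):=t(x)+\sigma(B_x)$. The strata of toric rank $t$ are the connected
components of the locus $t(x)=t$. The same description holds for $\A_{g,m}^*$,
which is finite over $\A_g^*$ and carries an action of $\Sp_{2g}(\Z/\ell^m)$.

(i) Consider a morphism from a trait to $\A_g^*$, with generic point $\eta$ and
closed point $s$. Then $B_\eta$ has semistable reduction. Let $G$ be the special
fiber of its semi-abelian model. Then $B_s$ is the abelian quotient of $G$, and
$t(s)-t(\eta)$ is the dimension of the torus of $G$. In particular
$\sigma(s)=t(\eta)+\sigma(G)$.

(ii) Each stratum of toric rank $t$ of $\A_{g,m}^*$ determines a direct summand of
rank $t$ of $(\Z/\ell^m)^{2g}$, equivariantly for $\Sp_{2g}(\Z/\ell^m)$. If an
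abelian variety $A$ with level structure over a discretely valued field
specializes to a point of this stratum, then the summand is the toric part of
$A[\ell^m]$.
\end{empt}

\begin{empt}
\label{EO}
An \emph{elementary sequence} is a function $\varphi$ on $\{0,\dots,g\}$ with
$\varphi(0)=0$ and $\varphi(i+1)-\varphi(i)\in\{0,1\}$. These sequences classify
the $p$-torsion of principally polarized abelian varieties of dimension $g$
(\cite{Oor01}). Let $S_\varphi\subset\A_g^*$ be the set of points $x$ such that the
product of $B_x$ and $t(x)$ ordinary elliptic curves has type $\varphi$. By
\cite{Oor01}, \cite[Ch.~6]{Box15} and \cite{GK19}, the following hold.
\begin{enumerate}
\item The set $S_\varphi$ is locally closed, of codimension
$c(\varphi):=\sum_{i=1}^g(i-\varphi(i))$. The complement of $S_\varphi$ in its
closure is a union of strata of larger codimension.
\item The $p$-rank on $S_\varphi$ is the largest $i$ such that $\varphi(i)=i$.
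\item Each $S_\varphi$ is affine.
\end{enumerate}
Let $\Sigma_j$ be the union of the strata with $c(\varphi)\geq j$. It is closed.
The difference $\Sigma_j\setminus\Sigma_{j+1}$ is a disjoint union of strata which
are open and closed in it, so it is affine.
\end{empt}

\begin{lem}
\label{count}
A stratum of $p$-rank at least $a$ has codimension at most $\binom{g-a+1}{2}$.
\end{lem}
\begin{proof}
We have $\varphi(i)=i$ for $i\leq a$ and $\varphi(i)\geq a$ for $i>a$. Hence
$c(\varphi)\leq\sum_{i>a}(i-a)$.
\end{proof}

\subsection{The central $p$-rank}

\begin{dfn}
Let $A$ be an abelian variety over a field of characteristic $p$. A
\emph{multiplicative projector} of $A$ is an element $e\in\End^0(A)\otimes\Q_p$
which acts on the Dieudonn\'e module over the algebraic closure as the projector
onto the part of slope $1$, along the other slopes.
\end{dfn}

\begin{empt}
\label{proj}
The algebra $\End^0(A)\otimes\Q_p$ acts faithfully on this module and preserves its
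slope decomposition. Therefore, if $e$ exists, it is unique, and it is a central
idempotent. It always exists when $A$ is defined over $k$. Indeed, factoring the
characteristic polynomial of a Frobenius endomorphism over $\Q_p$ according to
slopes expresses $e$ as a polynomial in this endomorphism.
\end{empt}

\begin{dfn}
Let $A$ be an abelian variety over an algebraically closed field of characteristic
$p$. The \emph{central $p$-rank} $r(A)$ is the largest rank of $e\,\DD(A)$, where
$e$ runs over the central idempotents of $\End^0(A)\otimes\Q_p$ such that
$e\,\DD(A)$ has only the slope $1$.
\end{dfn}

\begin{rem}
\label{typeIV}
If $A$ has no factor of type IV, then $r(A)=0$. Indeed, the Rosati involution then
fixes the center of $\End^0(A)$. So for every central idempotent $e$, the slopes of
$e\,\DD(A)$ are symmetric about $1/2$.
\end{rem}

\begin{lem}
\label{constant}
Let $A$ be an abelian scheme over a variety $S$, and let $e\in\End^0(A)\otimes\Q_p$
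be an idempotent. If $e\,\DD(A_s)$ has rank $a$ and only the slope $1$ at one
geometric point $s$, then the same is true at every geometric point.
\end{lem}
\begin{proof}
The image of $e$ is a direct summand of the Dieudonn\'e $F$-isocrystal of $A$. Its
rank and the sum of its slopes are constant on $S$ (see \cite[\S2.3]{Kat79}). All its
slopes are at most $1$, and the lemma follows.
\end{proof}

\section{Complete families of constant $p$-rank}

\subsection{The curve case}

\begin{empt}
\label{pal}
Let $U$ be a smooth affine curve over a finite field. We need two results on
$F$-isocrystals. First, the functor from overconvergent to convergent
$F$-isocrystals on $U$ is fully faithful (\cite{Ked04}). Secondly, let $B$ be an
abelian scheme over $U$, and let $\DD^\dag(B)$ be its overconvergent
$F$-isocrystal. Then $\DD^\dag(B)$ is semi-simple, and all its endomorphisms come
from $\End^0(B)\otimes\Q_p$ (\cite[Theorems 1.1 and 1.2]{Pal22}, which builds on
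\cite{dJ98}).
\end{empt}

\begin{prop}
\label{curve}
Let $C$ be a smooth projective curve over $k$, and let $\G$ be a semi-abelian scheme
over $C$ whose generic fiber $B$ is an abelian variety. Assume that all the
geometric fibers have the same $p$-rank $f$. Then $\G$ is an abelian scheme.
Moreover, some element of $\End^0(\G)\otimes\Q_p$ induces the multiplicative
projector on every fiber.
\end{prop}
\begin{proof}
We descend the situation to a finite field.

The kernel of the $n$-th relative Frobenius of $\G$ is finite and flat over $C$.
Every geometric fiber of its Cartier dual has $p^{nf}$ points. So this dual has a
finite \'etale quotient of order $p^{nf}$ (\cite[II.4.8]{Mes72}). Dualizing and
letting $n$ vary, we get a $p$-divisible group $M\subset\G$ over $C$, of
multiplicative type and of height $f$. On each fiber it is the largest such
subgroup. It is stable under $\End(B)=\End(\G)$.

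Let $U\subset C$ be a dense affine open subset over which $\G$ is abelian. The
$F$-isocrystal $\DD(M)$ is defined on the complete curve $C$, so its restriction to
$U$ is overconvergent. By full faithfulness, the surjection
$\DD(\G|_U)\to\DD(M|_U)$ is a morphism of overconvergent $F$-isocrystals. By
\ref{pal}, it splits, and the associated idempotent is an element
$e\in\End^0(B)\otimes\Q_p$. Its image has slope $1$ and rank $f$, so $e$ is the
multiplicative projector of $B$.

Let $T$ be the torus of a closed geometric fiber of $\G$. We show that $T=0$. Let
$K$ be the center of $\End^0(B)$, so that $e\in K\otimes\Q_p$, and let $*$ be the
Rosati involution of a polarization. Then $e^*$ is the projector onto the part of
slope $0$. Hence $e$ acts as $1$, and $e^*$ acts as $0$, on the rational character
group of $M$. This group is a lisse sheaf on $C$, so the same holds on every fiber.
Since $T[p^\infty]$ lies in a fiber of $M$, the traces of $e$ and $e^*$ on
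$X^*(T)\otimes\Q_p$ are $\dim T$ and $0$ respectively.

On the other hand, $K$ is a product of number fields $K_i$, and each of them is stable
under the positive involution $*$. The trace form of the $K$-module
$X^*(T)\otimes\Q$ is a linear combination of the forms $\mathrm{Tr}_{K_i/\Q}$, so it
is invariant under $*$. Thus $\dim T=0$, and $\G$ is an abelian scheme. The last
assertion follows from Lemma \ref{constant}, because every fiber has $p$-rank $f$.
\end{proof}

\subsection{Connected bases}
We shall use repeatedly that any two closed points of a connected projective
$k$-scheme are joined by a chain of irreducible curves.

\begin{cor}
\label{toric}
Let $Y$ be a connected projective $k$-scheme, and let $Y\to\A_g^*$ be a morphism along
which the $p$-rank is constant. Then the toric rank is constant on $Y$.
\end{cor}
\begin{proof}
We may assume that $Y$ is a smooth projective curve. We then apply Proposition
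\ref{curve} to the semi-abelian model of the generic abelian part, and use
\ref{satake} (i).
\end{proof}

\begin{empt}
\label{coord}
The projectors have coefficients in $\Q_p$, so they do not act on $\ell$-adic Tate
modules. We therefore pass to their rational coordinates. Let $A$ be an abelian scheme
of constant $p$-rank over a projective $k$-scheme $Y$. For $y\in Y(k)$, let $e_y$ be
the multiplicative projector of $A_y$. Given a $\Q$-linear form
$\chi\colon\Q_p\to\Q$, we put
\[
u_y^\chi:=(1\otimes\chi)(e_y)\in\End^0(A_y).
\]
\end{empt}

\begin{cor}
\label{horizontal}
Let $\nu\colon C\to Y$ be a morphism from a smooth projective curve. There is an element
$u_C^\chi\in\End^0(\nu^*A)$ which specializes to $u_{\nu(c)}^\chi$ at every
$c\in C(k)$.
\end{cor}
\begin{proof}
We apply $1\otimes\chi$ to the element given by Proposition \ref{curve}.
Specialization is $\Q$-linear, so it commutes with $1\otimes\chi$.
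\end{proof}

\section{A Lefschetz theorem for the multiplicative projector}

\subsection{Connectedness}

\begin{dfn}
Let $X$ be a projective variety, and let $d\geq0$. A closed subset $Y$ has
\emph{depth at most $d$} in $X$ if there are closed subsets
$X=F_0\supset F_1\supset\dots\supset F_d=Y$ such that each $F_j\setminus F_{j+1}$ is
affine, possibly empty.
\end{dfn}

This property is preserved by inverse images under finite morphisms.

\begin{lem}
\label{connected}
Let $X$ be a normal projective variety of dimension $n$, and let $Y$ have depth at most
$d$ in $X$. If $d\leq n$, then $Y$ is not empty. If $d\leq n-1$, then $Y$ is connected.
\end{lem}
\begin{proof}
Let $P$ be the perverse $\ell$-adic intersection complex of $X$. Its cohomology sheaves
vanish in degrees less than $-n$. Since $X$ is normal, $\mathcal{H}^{-n}(P)=\Q_\ell$.
Hence $H^{-n}(X,P)=\Q_\ell$ and $H^{-n}(Y,P)=H^0(Y,\Q_\ell)$.

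Put $U_j:=F_j\setminus F_{j+1}$. The open immersion $U_j\to F_j$ is affine, so extension
by zero along it is t-exact (\cite[4.1.3]{BBD82}). The localization triangle then shows
by induction that $P|_{F_j}$ lies in perverse degrees $\geq-j$. By Artin's vanishing
theorem (\cite[4.1.2]{BBD82}), we have $H^i_c(U_j,P)=0$ for $i<-j$. Therefore
\[
H^i_c(X\setminus Y,P)=0\qquad\text{for }i\leq-d.
\]
So the restriction $H^{-n}(X,P)\to H^{-n}(Y,P)$ is injective if $d\leq n$, and bijective
if $d\leq n-1$.
\end{proof}

\subsection{Extension of the projector}

\begin{empt}
\label{setting}
In this subsection, we fix the following data.
\begin{itemize}
\item A normal projective variety $X$ of dimension $n$, and a morphism $X\to\A_g^*$ such
that the inverse image $X^\circ$ of $\A_g$ is not empty.
\item A closed subset $Y$ of depth at most $n-1$ in $X$, on which the $p$-rank is
constant.
\end{itemize}
Let $A$ be the abelian scheme over $X^\circ$. We choose a symplectic basis of the
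$\ell$-adic Tate module of its geometric generic fiber. Let
$\Gamma\subset\Sp_{2g}(\Z_\ell)$ be the image of $\pi_1(X^\circ)$, and let $\Gamma_m$ be
its reduction modulo $\ell^m$. The group $\Gamma$ acts semi-simply on
$V:=\Q_\ell^{2g}$, because the corresponding lisse sheaf is pure and $X^\circ$ is normal
(\cite[3.4.1 (iii)]{Del80}).

Let $X_m$ be the normalization of $X$ in the field generated by the $\ell^m$-torsion
points. It is a normal projective variety with an action of $\Gamma_m$. Since
$\A_{g,m}^*$ is finite over $\A_g^*$, we have a $\Gamma_m$-equivariant morphism
$X_m\to\A_{g,m}^*$. The inverse image $Y_m$ of $Y$ is stable under $\Gamma_m$. By Lemma
\ref{connected}, \emph{$Y_m$ is connected and not empty for every $m\geq0$}.
\end{empt}

\begin{lem}
\label{interior}
The subset $Y$ is contained in $X^\circ$.
\end{lem}
\begin{proof}
By Corollary \ref{toric}, the toric rank has a constant value $t$ on $Y$. Since $Y_m$ is
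connected, it maps into a single stratum of toric rank $t$ of $\A_{g,m}^*$. Let
$W_m\subset(\Z/\ell^m)^{2g}$ be the summand attached to this stratum in \ref{satake}
(ii). It is stable under $\Gamma_m$.

Choose a morphism $\Spec k[[s]]\to X$ which sends the closed point into $Y$ and the
generic point into $X^\circ$. Let $A'$ be the resulting abelian variety over $k((s))$.
Over the integral closure of $k[[s]]$ in an algebraic closure of $k((s))$, the morphism
lifts compatibly to all the $X_m$, and the closed point lands in $Y_m$. This identifies
$V_\ell(A')$ with $V$, in such a way that the absolute Galois group $I$ of $k((s))$ acts
through $\Gamma$. By \ref{satake} (ii), the toric part of $V_\ell(A')$ becomes
$W:=(\varprojlim W_m)\otimes\Q_\ell$, which is stable under $\Gamma$.

Since $A'$ is semistable, $I$ acts trivially on $W$ and on $V/W$
(\cite[Exp.~IX]{SGA7}). By semi-simplicity, $V\cong W\oplus V/W$ as a representation of
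$\Gamma$. Hence $I$ acts trivially on $V$. So $A'$ has good reduction, and $t=0$.
\end{proof}

\begin{thm}
\label{lefschetz}
Let $y_0\in Y(k)$. The multiplicative projector of $A_{y_0}$ is the specialization of a
central idempotent of $\End^0(A)\otimes\Q_p$.
\end{thm}
\begin{proof}
By Lemma \ref{interior}, $A$ restricts to an abelian scheme on $Y$, and we may use the
notation of \ref{coord}. Put $E:=\End^0(A)$ and $E_0:=\End^0(A_{y_0})$. Specialization
identifies $E$ with a subalgebra of $E_0$. By \ref{proj}, it suffices to show that
$e_{y_0}\in E\otimes\Q_p$. Equivalently, we must show that $u_{y_0}^\chi\in E$ for every
$\chi$.
\medskip

\noindent
{\bf 1)} We first show that $u_{y_0}^\chi$ commutes with $\pi_1(X^\circ,y_0)$.

After multiplying $\chi$ by a power of $\ell$, we may assume that $u_{y_0}^\chi$ preserves
$T_\ell(A_{y_0})$. By Corollary \ref{horizontal} and the connectedness of $Y$, the element
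$u_y^\chi$ then preserves $T_\ell(A_y)$ for every $y\in Y(k)$.

A point $y'\in Y_m(k)$ above $y$ provides a basis of $A_y[\ell^m]$. Let $u(y')$ be the
matrix of $u_y^\chi$ in this basis. If $C\to Y_m$ is a morphism from a smooth projective
curve, then $u_C^\chi$ acts on the constant group scheme $(\Z/\ell^m)^{2g}$ over $C$. So
the function $u$ is constant along $C$. Since $Y_m$ is connected, $u$ is constant on
$Y_m(k)$.

Moving $y'$ by an element of $\Gamma_m$ conjugates $u(y')$ by this element. Hence the
constant value of $u$ commutes with $\Gamma_m$. This holds for every $m$, which proves the
claim.
\medskip

\noindent
{\bf 2)} Choose a finite field $\F_q$ over which $X^\circ$, $A$, $y_0$ and all the
endomorphisms of $A_{y_0}$ are defined. The arithmetic fundamental group of $X^\circ$ over
$\F_q$ is topologically generated by the geometric one and the Frobenius at $y_0$. The
element $u_{y_0}^\chi$ commutes with both.

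Tate's conjecture on endomorphisms holds over finitely generated fields of characteristic
$p$, by theorems of Zarhin and Mori (see \cite[Ch.~XII]{MB85} and \cite{Zar14}). Moreover,
endomorphisms of the generic fiber extend over the normal scheme $X^\circ$
(\cite[I.2.7]{FC90}). Therefore $u_{y_0}^\chi\in E\otimes\Q_\ell$. Inside
$E_0\otimes\Q_\ell$, which acts faithfully on $V_\ell(A_{y_0})$, we have
$(E\otimes\Q_\ell)\cap E_0=E$. This concludes the proof.
\end{proof}

\section{The $p$-rank in large families}
Throughout this section, $g\geq2$, and $Z$ is a closed subvariety of $\A_g^*$ which meets
$\A_g$. We denote by $A_Z$ its fiber over an algebraic closure $\Omega$ of $k(Z)$. We denote
by $c$ the codimension of the Ekedahl--Oort stratum containing the generic point of $Z$, and
by $f$ the smallest $p$-rank of a point of $Z$.

\subsection{Proof of the main result}

\begin{empt}
\label{cover}
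Let $X$ be the normalization of $Z$ in a finite extension of $k(Z)$ over which all the
endomorphisms of $A_Z$ are defined. With the notation of \ref{setting}, we then have
$\End^0(A)=\End^0(A_Z)$. Since $X\to\A_g^*$ is finite and lands in $\Sigma_c$, the inverse
image of $\Sigma_{c+d}$ has depth at most $d$ in $X$.

By Lemma \ref{count}, this inverse image is empty for $c+d=\binom{g-f+1}{2}+1$. So the first
part of Lemma \ref{connected} recovers the known bound \eqref{old}:
\begin{equation}
\label{oldbis}\tag{$\star\star$}
\dim Z+c\leq\binom{g-f+1}{2}.
\end{equation}
\end{empt}

\begin{thm}
\label{main}
Assume that $\dim Z+c\geq\binom{g-f}{2}+2$. Then $f=r(A_Z)$, and the value $f$ is attained at
a point of $Z\cap\A_g$.
\end{thm}
\begin{proof}
If $Z$ is a point, this follows from \ref{proj}. We assume that $n:=\dim Z\geq1$, and we put
\[
d:=\max\Bigl\{0,\ \binom{g-f}{2}+1-c\Bigr\}.
\]
By hypothesis, $d\leq n-1$. Let $Y\subset X$ be the inverse image of $\Sigma_{c+d}$. By Lemma
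\ref{count}, a stratum of $p$-rank at least $f+1$ has codimension at most
$\binom{g-f}{2}<c+d$. So the $p$-rank is equal to $f$ everywhere on $Y$, and we are in the
situation of \ref{setting}.

By Lemmas \ref{connected} and \ref{interior}, there is a point $y_0\in Y(k)$, and it lies in
$X^\circ$. This proves the second assertion.

Let $e$ be the central idempotent given by Theorem \ref{lefschetz}. By Lemma \ref{constant},
$e\,\DD(A_Z)$ has rank $f$ and only the slope $1$. Hence $r(A_Z)\geq f$. Conversely, applying
Lemma \ref{constant} to an idempotent which realizes $r(A_Z)$, we get
$r(A_Z)\leq\sigma(A_{y_0})=f$.
\end{proof}

\begin{cor}
\label{drop}
Let $1\leq h\leq g-1$. Assume that $r(A_Z)<g-h$, which is the case if $A_Z$ has no factor of
type IV. If $\dim Z\geq\binom{h}{2}+2$, then $Z$ has a point of $p$-rank less than $g-h$.
\end{cor}
\begin{proof}
Otherwise $g-f\leq h$, and Theorem \ref{main} gives $r(A_Z)=f\geq g-h$. The statement about type
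IV is Remark \ref{typeIV}.
\end{proof}

\subsection{Optimality}

\begin{prop}
\label{sharp}
Let $1\leq h\leq g-1$. There is a subvariety $Z$ of dimension $\binom{h}{2}+1$ on which the
$p$-rank is at least $g-h$, and such that every simple factor of $A_Z$ has endomorphism ring $\Z$.
\end{prop}
\begin{proof}
Put $a:=g-h+1\geq2$. In $\A_a^*$, the boundary and the locus of $p$-rank at most $a-2$ both have
codimension at least $2$. Hence a general complete intersection curve $C$ of very ample divisors
lies in $\A_a$, and the $p$-rank on $C$ is at least $a-1=g-h$.

The Frattini subgroup of $\Sp_{2a}(\Z_\ell)$ is open, so it contains the principal congruence
subgroup of some level $\ell^m$. By Bertini's theorem (\cite[6.3]{Jou83}), the inverse image of a
general $C$ in the variety $\A_{a,m}$ is irreducible. The monodromy group of $C$ is then
$\Sp_{2a}(\Z_\ell)$. So the geometric generic fiber over $C$ has endomorphism ring $\Z$. The same
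holds for the geometric generic fiber over $\A_{h-1}$ if $h\geq2$.

Let $Z$ be the closure in $\A_g^*$ of the image of the product morphism
$C\times\A_{h-1}\to\A_g$. This morphism is quasi-finite, so $\dim Z=1+\binom{h}{2}$. Every point of
$Z$ is a specialization, along a trait, of a product whose first factor is parametrized by the
complete curve $C$. By \ref{satake} (i), its $p$-rank is at least $g-h$.
\end{proof}

\begin{rem}
For $h\leq2$ the bound is attained by families with monodromy group $\Sp_{2g}(\Z_\ell)$ as well.
Indeed, a general complete intersection of dimension $h$ avoids the locus of $p$-rank less than $g-h$.
For $h\geq3$ our examples are products. We do not know whether a generically ordinary family with open
monodromy and of dimension $h+1$ always has a point of $p$-rank less than $g-h$.
\end{rem}

\subsection{Applications}
In this subsection, we treat the locus of $p$-rank zero. It is contained in $\A_g$, so the results can
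be read on $\A_g$ itself.

\begin{empt}
\label{leaves}
We recall some dimension formulas from Oort's theory of foliations (\cite[\S\S3--5]{Oor04} and
\cite{Oor09}). Let $\xi$ be a symmetric Newton polygon with slopes $\frac12\pm\nu_i$, where
$1\leq i\leq g$ and $0\leq\nu_i\leq\frac12$. Let $\mathcal{W}_\xi\subset\A_g$ be the locus where the
Newton polygon is $\xi$. Its central leaves have dimension
\[
\gamma(\xi)=\sum_i2\nu_i+\sum_{i<j}2\max\{\nu_i,\nu_j\},
\]
and its isogeny leaves have dimension $\dim\mathcal{W}_\xi-\gamma(\xi)$. The almost product structure
of $\mathcal{W}_\xi$ has the following consequences.

(i) Over an algebraically closed extension of $k$, an abelian variety with Newton polygon $\xi$ is
isogenous to a point of a fixed central leaf. So it is isogenous to an abelian variety defined over a
subfield of transcendence degree at most $\gamma(\xi)$.

(ii) Let $L\supset k$ be algebraically closed. Suppose that the geometric generic fiber of a subvariety of
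$\mathcal{W}_\xi\otimes L$ is isogenous to an abelian variety defined over $L$. Then this subvariety lies
in an isogeny leaf, so its dimension is at most $\dim\mathcal{W}_\xi-\gamma(\xi)$.
\end{empt}

\begin{lem}
\label{factor}
Assume that $A_Z$ has an isogeny factor $B$ which is defined over $k$, with $\dim B\geq2$ and
$\sigma(B)=1$. Then $\codim Z\geq2g-1$.
\end{lem}
\begin{proof}
Write $A_Z\sim B\times A'$, and let $\xi$ and $\xi'$ be the Newton polygons of $A_Z$ and $A'$. By
\ref{leaves} (i), $A_Z$ is isogenous to an abelian variety defined over an algebraically closed subfield
$L\subset\Omega$ of transcendence degree at most $\gamma(\xi')$. We apply \ref{leaves} (ii) to the closure
over $L$ of the moduli point of $A_Z$, and we get
\[
\codim Z\geq\codim\mathcal{W}_\xi+\gamma(\xi)-\gamma(\xi').
\]
The $p$-rank on $\mathcal{W}_\xi$ is $1+\sigma(A')$, so $\codim\mathcal{W}_\xi\geq g-1-\sigma(A')$.

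The difference $\gamma(\xi)-\gamma(\xi')$ is the sum of the terms of $\gamma(\xi)$ which involve an index
belonging to $B$. One such index has $\nu_i=\frac12$, and the terms involving it add up to $g$. Pairing a
second index of $B$ with the indices $j$ of $A'$ such that $\nu_j=\frac12$ contributes a further
$\sigma(A')$. Hence $\codim Z\geq2g-1$.
\end{proof}

\begin{thm}
\label{rankzero}
Assume that $\codim Z\leq2g-3$. Then $Z$ has no point of $p$-rank zero if and only if $A_Z$ contains an
ordinary elliptic curve defined over $k$. The statement fails in codimension $2g-2$.
\end{thm}
\begin{proof}
An ordinary elliptic curve in $A_Z$ which is defined over $k$ is an isogeny factor of every fiber over
$Z\cap\A_g$. This proves the ``if'' part.

Conversely, suppose that $f\geq1$. The hypothesis means that $\dim Z\geq\binom{g-1}{2}+2$. By
\eqref{oldbis} we must have $f=1$, and Theorem \ref{main} gives $r(A_Z)=1$.

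Thus there are an isotypic factor $B$ of $A_Z$ and a prime $\mathfrak{p}\mid p$ of the center $K$ of
$\End^0(B)$ such that $B[\mathfrak{p}^\infty]$ is multiplicative of height $1$. This height is the product
of the two integers $[K_{\mathfrak{p}}:\Q_p]$ and $2\dim B/[K:\Q]$. Hence $[K:\Q]=2\dim B$, and $B$ has
complex multiplication. By a theorem of Grothendieck (see \cite{Oor73}), $B$ is isogenous to an abelian
variety $B_0$ defined over $k$.

Since $B_0$ is an isogeny factor of every fiber and $f=1$, we have $\sigma(B_0)=1$. Lemma \ref{factor} then
forces $\dim B_0=1$. So $A_Z$ contains an elliptic curve isogenous to $B_0$. Such a curve is ordinary and
defined over $k$.

For the last assertion, take $h=g-1$ in Proposition \ref{sharp}. The resulting subvariety has codimension
$2g-2$ and no point of $p$-rank zero. Its generic fiber contains no elliptic curve defined over $k$, since
such a curve has endomorphism ring larger than $\Z$.
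\end{proof}

\begin{cor}
Let $m_g$ be the largest dimension of a complete subvariety of $\A_g$ without points of $p$-rank zero. Then
\[
\binom{g-1}{2}\leq m_g\leq\binom{g-1}{2}+1,
\]
and the upper bound is attained for $g=2$ and $g=3$.
\end{cor}
\begin{proof}
The locus of $p$-rank zero in $\A_{g-1}$ is complete, of dimension $\binom{g-1}{2}$ (\cite{Oor74},
\cite{NO80}). Its product with an ordinary elliptic curve gives the lower bound. A general complete
intersection of dimension $g-1$ in $\A_g^*$ avoids both the boundary and the locus of $p$-rank zero. For
$g=2$ and $g=3$ we have $g-1=\binom{g-1}{2}+1$.

Suppose that $Z\subset\A_g$ is complete, has no point of $p$-rank zero, and has dimension at least
$\binom{g-1}{2}+2$. By Theorem \ref{rankzero}, $A_Z$ contains an ordinary elliptic curve $B$ defined over
$k$. Let $A'$ be the complementary abelian subvariety. The kernel of $B\times A'\to A_Z$ and the kernel of
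the induced polarization on $A'$ are both isomorphic to $B\cap A'$. So they have no local-local part.
Dividing $A'$ by a maximal isotropic subgroup of the second kernel, we get a principally polarized abelian
variety $A''$ (\cite[\S23]{Mum70}).

An abelian variety has only finitely many subgroup schemes of given order without local-local part, and they
do not change under extensions of algebraically closed fields. Hence $A_Z$, with its polarization and level
structure, is defined over any algebraically closed field of definition of $A''$. Choose a level structure on
$A''$, and let $Z''\subset\A_{g-1}$ be the closure of its moduli point. We obtain $\dim Z\leq\dim Z''$.

Since $Z$ is complete, $A_Z$ has good reduction at every valuation of $\Omega$. The same is then true of its
isogeny factor $A''$, so $Z''$ is complete. By \cite{vdG99}, a complete subvariety of $\A_{g-1}$ has dimension
at most $\binom{g-1}{2}$. This is a contradiction.
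\end{proof}

\begin{thebibliography}{BBD82}
\footnotesize

\bibitem[Amb23]{Amb23} E.~Ambrosi, \emph{Perfect points of abelian varieties},
Compos. Math. \textbf{159} (2023).

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein and P.~Deligne,
\emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Box15]{Box15} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura
varieties and Galois representations}, Ph.D. thesis, Harvard University, 2015.

\bibitem[Che26]{Che26} H.~Cheng, \emph{Positivity of Hodge bundles and rigidity of
modular morphisms in positive characteristic}, arXiv:2612.10067.

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil. II},
Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[dJ98]{dJ98} A.~J.~de~Jong, \emph{Homomorphisms of Barsotti--Tate groups and
crystals in positive characteristic}, Invent. Math. \textbf{134} (1998).

\bibitem[FC90]{FC90} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian
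varieties}, Springer, 1990.

\bibitem[GK19]{GK19} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants,
Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem[Hel22]{Hel22} D.~Helm, \emph{An ordinary abelian variety with an \'etale
self-isogeny of $p$-power degree and no isotrivial factors},
Math. Res. Lett. \textbf{29} (2022).

\bibitem[Jou83]{Jou83} J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et
applications}, Birkh\"auser, 1983.

\bibitem[Kat79]{Kat79} N.~Katz, \emph{Slope filtration of $F$-crystals},
Ast\'erisque \textbf{63} (1979).

\bibitem[Ked04]{Ked04} K.~Kedlaya, \emph{Full faithfulness for overconvergent
$F$-isocrystals}, in Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[Kob75]{Kob75} N.~Koblitz, \emph{$p$-adic variation of the zeta-function over
families of varieties defined over finite fields}, Compos. Math. \textbf{31} (1975).

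\bibitem[Lan13]{Lan13} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type
Shimura varieties}, Princeton Univ. Press, 2013.

\bibitem[MB81]{MB81} L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es
ab\'eliennes sur $\mathbb{P}^1$}, Ast\'erisque \textbf{86} (1981).

\bibitem[MB85]{MB85} L.~Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes},
Ast\'erisque \textbf{129} (1985).

\bibitem[Mes72]{Mes72} W.~Messing, \emph{The crystals associated to Barsotti--Tate
groups}, Lecture Notes in Math. \textbf{264}, Springer, 1972.

\bibitem[Mum70]{Mum70} D.~Mumford, \emph{Abelian varieties}, Oxford Univ. Press, 1970.

\bibitem[NO80]{NO80} P.~Norman and F.~Oort, \emph{Moduli of abelian varieties},
Ann. of Math. \textbf{112} (1980).

\bibitem[Oor73]{Oor73} F.~Oort, \emph{The isogeny class of a CM-type abelian variety is
defined over a finite extension of the prime field},
J. Pure Appl. Algebra \textbf{3} (1973).

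\bibitem[Oor74]{Oor74} F.~Oort, \emph{Subvarieties of moduli spaces},
Invent. Math. \textbf{24} (1974).

\bibitem[Oor01]{Oor01} F.~Oort, \emph{A stratification of a moduli space of abelian
varieties}, in Moduli of abelian varieties, Progr. Math. \textbf{195}, 2001.

\bibitem[Oor04]{Oor04} F.~Oort, \emph{Foliations in moduli spaces of abelian varieties},
J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[Oor09]{Oor09} F.~Oort, \emph{Foliations in moduli spaces of abelian varieties and
dimension of leaves}, in Algebra, arithmetic, and geometry II,
Progr. Math. \textbf{270}, 2009.

\bibitem[P\'al22]{Pal22} A.~P\'al, \emph{The $p$-adic monodromy group of abelian varieties
over global function fields of characteristic $p$}, Doc. Math. \textbf{27} (2022).

\bibitem[R\"os20]{Ros20} D.~R\"ossler, \emph{On the group of purely inseparable points of
an abelian variety defined over a function field of positive characteristic, II},
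Algebra Number Theory \textbf{14} (2020).

\bibitem[RV04]{RV04} M.~Roth and R.~Vakil, \emph{The affine stratification number and the
moduli space of curves}, CRM Proc. Lecture Notes \textbf{38} (2004).

\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie
alg\'ebrique I}, Lecture Notes in Math. \textbf{288}, Springer, 1972.

\bibitem[Tsu21]{Tsu21} N.~Tsuzuki, \emph{Constancy of Newton polygons of $F$-isocrystals on
abelian varieties and isotriviality of families of curves},
J. Inst. Math. Jussieu \textbf{20} (2021).

\bibitem[vdG99]{vdG99} G.~van~der~Geer, \emph{Cycles on the moduli space of abelian
varieties}, in Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem[Zar14]{Zar14} Yu.~Zarhin, \emph{Abelian varieties over fields of finite
characteristic}, Cent. Eur. J. Math. \textbf{12}  (2014).

\end{thebibliography}

\end{document}
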